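\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry,enumerate,hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bV}{\mathbf{V}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Viscous flows with large flux in a nozzle]{On the Prandtl system in a nozzle and Leray's problem with large flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Steady viscous flows in a slowly varying nozzle are governed to leading order by the Prandtl system, with an unknown pressure determined by the flux. We prove that this system has a unique global smooth solution without backflow joining the Poiseuille flows at the two ends, whenever the flux times the largest rate of widening of the nozzle is less than $2$. In particular, it is solvable for every flux in every converging nozzle. Under the same one-sided condition we solve Leray's problem for the Navier--Stokes equations, in nozzles with wall slope of order $\eps$, for all fluxes up to $\eps^{-1-\sigma}$, where $\sigma>0$ is an absolute constant. These solutions need not be close to a Poiseuille flow in the distorted part of the nozzle. When the flux is much larger than $\eps^{-1}$ they have boundary layers and converge to a steady solution of the hydrostatic Euler equations. The key point is that the flux constraint turns concavity of the velocity profile into a favorable pressure gradient, which in turn preserves concavity. The same two signs make the linearized Navier--Stokes operator coercive.
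\end{abstract}

\maketitle

\section{Introduction and main results}

Leray's problem asks for a steady solution of the Navier--Stokes equations, in a nozzle with straight ends, which carries a prescribed flux and tends to the Poiseuille flow at each end \cite{Galdi}. It was solved for small flux by Amick \cite{Amick}. For large flux Ladyzhenskaya and Solonnikov \cite{LS} constructed solutions, but their behavior at infinity is not known, and the problem is open; see \cite{GGKRS} for a recent account.

Leung, Wong and Xie \cite{LWX} proposed to approach this problem through the models for narrow nozzles. They solved the inviscid model, the steady hydrostatic Euler equations, and named the Prandtl system in a nozzle and Leray's problem as the next two goals. This paper treats both, in the following class of nozzles.

\begin{assumption}\label{ass}
The functions $s_0,s_1\in C^\infty(\RR)$ are constant on $(-\infty,-L]$ and on $[L,\infty)$ for some $L>0$, and the width $s:=s_1-s_0$ is positive.
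\end{assumption}

No symmetry is assumed, and the variation of the width may be arbitrarily large. Put
\[
\Omega:=\{(x,y):s_0(x)<y<s_1(x)\},\qquad \Omega_\eps:=\{(x_1,x_2):(\eps x_1,x_2)\in\Omega\}.
\]
With $s_\pm:=s(\pm L)$, the Poiseuille profiles of unit flux at the two ends are
\[
u_\pm(y):=6s_\pm^{-3}\,(y-s_0(\pm L))(s_1(\pm L)-y).
\]
Leray's problem with flux $\Phi>0$ and unit viscosity is to solve
\begin{equation}\label{NS}
\left\{\begin{aligned}
&-\Delta\bV+\bV\cdot\nabla\bV+\nabla p=0,\quad \operatorname{div}\bV=0\quad\text{in }\Omega_\eps,\\
&\bV=0\quad\text{on }\partial\Omega_\eps,\\
&\bV-(\Phi u_\pm,0)\in H^1(\Omega_\eps\cap\{\pm x_1>L/\eps\}).
\end{aligned}\right.
\end{equation}
Set $x=\eps x_1$, $y=x_2$, $\bV=\Phi(u,\eps v)$, $p=\Phi P/\eps$ and $R=\eps\Phi$. Dropping the terms of relative order $\eps^2$ leads to the Prandtl (or hydrostatic Navier--Stokes) system
\begin{equation}\label{Pr}
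\left\{\begin{aligned}
&R(uu_x+vu_y)+P_x=u_{yy},\quad P_y=0,\quad u_x+v_y=0\quad\text{in }\Omega,\\
&u=v=0\quad\text{on }\partial\Omega,\qquad \int_{s_0(x)}^{s_1(x)}u\,dy=1.
\end{aligned}\right.
\end{equation}
The parameter $R$ is the flux in the new variables. In contrast with the classical boundary layer problem, the pressure is an unknown, determined only up to a constant. We call a solution \emph{attached} if $u>0$ in $\Omega$ and $u_y\ne0$ on $\partial\Omega$. Its stream function $\psi$ is defined by $u=\psi_y$, $v=-\psi_x$ and $\psi=0$ on the lower wall.

We study the following three questions:
\begin{enumerate}[(i)]
\item the existence, uniqueness and far field behavior of global solutions of \eqref{Pr};
\item the solvability of \eqref{NS} when $\eps\Phi$ is not small;
\item the limit of these flows as $\eps\Phi\to\infty$.
\end{enumerate}

\begin{theorem}[Prandtl system]\label{thmA}
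Let Assumption \ref{ass} hold, and let $R>0$ satisfy
\begin{equation}\label{cond}
R\,\max_\RR s'<2.
\end{equation}
Then \eqref{Pr} has an attached solution $(u,v,P)\in C^\infty(\overline\Omega)$ with the following properties.
\begin{enumerate}[(a)]
\item $u_{yy}\le0$ and $P_x\le 0$ in $\Omega$.
\item $(u,v)=(u_-,0)$ for $x\le-L$. As $x\to+\infty$, $(u-u_+,v)$ and all its derivatives decay exponentially.
\item For every $k$ there are $K_k$, depending only on $k$, and $C_k$, depending only on $k$ and the nozzle, such that
\[
\|\psi\|_{C^k(\overline\Omega)}+\|\psi_x\|_{H^k(\Omega)}\le C_k(R+R^{-1})^{K_k}.
\]
\end{enumerate}
It is the only smooth attached solution for which $(u-u_-,v)$ and each of its derivatives tend to zero uniformly as $x\to-\infty$.
\end{theorem}

\begin{remark}
Condition \eqref{cond} restricts only the widening of the nozzle. If $s'\le0$, it holds for every $R$, so the flow never separates, however large the flux and however strong the contraction. Some restriction on widening is to be expected, since the Jeffery--Hamel flows in a diverging wedge develop backflow when the flux times the opening angle is large. We do not claim that the constant $2$ is sharp.
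\end{remark}

\begin{theorem}[Leray's problem]\label{thmB}
There is an absolute constant $\sigma>0$ with the following property. Under Assumption \ref{ass} there is $\eps_0>0$ such that, whenever
\begin{equation}\label{range}
0<\eps\le\eps_0,\qquad 0<\Phi\le\eps^{-1-\sigma},\qquad \eps\Phi\,\max_\RR s'<2,
\end{equation}
Leray's problem \eqref{NS} has a smooth solution with $V_1>0$ in $\Omega_\eps$. It tends uniformly to $(\Phi u_\pm,0)$ as $x_1\to\pm\infty$.

Suppose in addition that $\Phi\ge\eps^{-1+\sigma}$, and put $\bV^a:=\Phi\,(u,\eps v)(\eps x_1,x_2)$, where $(u,v)$ is given by Theorem \ref{thmA} with $R=\eps\Phi$. Then
\begin{equation}\label{close}
\|\bV-\bV^a\|_{H^1(\Omega_\eps)}\le\eps^{2/5},\qquad \|\bV-\bV^a\|_{C^1(\overline{\Omega_\eps})}\le\eps^{1/5}\Phi,
\end{equation}
and $\bV$ is the only solution with $\|\bV-\bV^a\|_{H^1(\Omega_\eps)}\le\eps^{1/10}$.
\end{theorem}

To describe these flows for large $\eps\Phi$, suppose that $s'\le0$, and write $u_-^2/2=z_-(\psi)$ as a function of the upstream stream function. Define $p^E(x)\le0$ and $\psi^E(x,y)$ by
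\begin{equation}\label{Euler}
\int_0^1\frac{dt}{\sqrt{2z_-(t)-2p^E(x)}}=s(x),\qquad \int_0^{\psi^E(x,y)}\frac{dt}{\sqrt{2z_-(t)-2p^E(x)}}=y-s_0(x).
\end{equation}
The first integral increases from $0$ to $s_-$ as $p^E$ runs over $(-\infty,0]$, so these functions are well defined. They satisfy $\psi^E_{yy}=z_-'(\psi^E)$. This is the stream function form of the steady hydrostatic Euler equations with inflow $u_-$, and \eqref{Euler} is the representation formula of \cite{LWX} for that inflow.

\begin{theorem}[Inviscid limit]\label{thmC}
Assume that $s'\le0$. As $R\to\infty$, the velocity $u$ of Theorem \ref{thmA} converges to $\psi^E_y$ locally uniformly in $\Omega$. The same holds for $\Phi^{-1}V_1(x/\eps,y)$, with $\bV$ as in Theorem \ref{thmB}, as $\eps\to0$ and $\eps\Phi\to\infty$ within the range \eqref{range}.
\end{theorem}

\begin{remark}
Wherever $s(x)<s_-$, the limit $\psi^E_y$ is positive on the walls. So the solutions of Theorem \ref{thmB} have boundary layers there, and after division by $\Phi$ they stay at a distance of order one from the local Poiseuille profile. They return to a Poiseuille flow only far downstream.
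\end{remark}

\begin{remark}
Theorem \ref{thmB} does not settle Leray's problem in general. For a given nozzle $\Omega_\eps$ it covers a bounded range of fluxes, the exponent $\sigma$ furnished by the proof is small, and separated flows are not treated.
\end{remark}

We now review the related work. Much of the work on Leray's problem with large flux concerns a neighborhood of the Poiseuille flow. The linearized problem in a strip was studied by Rabier \cite{Rabier} and by Sha, Wang and Xie \cite{SWX}. Its invertibility at every flux was proved by Galdi, Gazzola, Korobkov, Ren and Sperone \cite{GGKRS}. For axisymmetric flows in a straight pipe, see \cite{WX,SWX2}. In slowly varying domains, lubrication theory \cite{NP} applies when inertia is negligible, which here means $\eps\Phi\ll1$. Fraenkel \cite{Fraenkel} allowed inertia, and even separation, in channels whose wall angle changes so slowly that the flow is everywhere close to a Jeffery--Hamel flow; see also \cite{AF}. In all of these results on Leray's problem with large flux, the solution is locally near an explicit exact solution. In Theorem \ref{thmB} the leading term is instead a large solution of the nonlinear system \eqref{Pr}.

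System \eqref{Pr} is classical in fluid mechanics \cite{Williams,Smith}, but we know of no earlier global existence theorem for it in a nozzle with large data. For the Prandtl equation with a \emph{prescribed} pressure, global existence under a favorable gradient is due to Oleinik \cite{OS}, higher regularity was proved in \cite{GI1,WZ}, and separation under an adverse gradient in \cite{DM}. Steady boundary layer expansions were justified in \cite{GI2,GZ}. Gao and Xin \cite{GX} justified them in infinitely long convergent channels, where the outer flow is a sink flow and there are no Poiseuille ends. Inviscid nozzle flows with Poiseuille inflow were studied in \cite{LLSX}.

The proofs rest on three points. First, we use streamline coordinates, as in \cite{OS,LWX}. In these coordinates the flux constraint expresses $P_x$ as a weighted mean of $u_{yy}$, plus a multiple of $s'$. Under \eqref{cond}, concavity therefore forces $P_x<0$, and the maximum principle then preserves concavity.

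Second, the $x$-derivative of the solution satisfies an energy identity with the zeroth order coefficient $-\frac12u_{yy}-\frac32P_x\ge0$. This bounds the pressure gradient. An interpolation inequality which eliminates the pressure then bounds all derivatives without Gronwall's lemma, so that the constants are polynomial in $R$.

Third, we test the linearized Navier--Stokes equations with the stream function divided by $u$. This quotient goes back to McLeod for parallel flows (see \cite{GGKRS}), and was used for boundary layers by Guo and Iyer \cite{GI2} and by Gao and Zhang \cite{GZ}. Here it gives an identity in which the same coefficient appears, so the operator is coercive on the whole infinite nozzle.

Section \ref{sec2} contains the stream function formulation and some inequalities. Theorem \ref{thmA} is proved in Section \ref{sec3}, and Theorems \ref{thmB} and \ref{thmC} in Section \ref{sec4}.

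\section{Stream function formulation}\label{sec2}

Throughout, $c$ and $C$ are positive constants which depend only on the nozzle and on the number of derivatives involved, unless stated otherwise.

\subsection{Streamline coordinates}
Let $\Psi(\eta)=3\eta^2-2\eta^3$ and $U=\Psi'=6\eta(1-\eta)$. For a smooth attached solution, $\psi$ and $1-\psi$ vanish to exactly second order on the lower and the upper wall respectively. Hence $\eta:=\Psi^{-1}(\psi)$ is smooth on $\overline\Omega$, with $\eta_y>0$. Write the inverse map as $y=Y(x,\eta)$, and set
\begin{equation}\label{defs}
h:=Y_\eta,\qquad w:=\frac1{2h^2},\qquad \cD f:=(Uf_\eta+2U'f)_\eta=U^{-2}(U^3f_\eta)_\eta-24f .
\end{equation}
In Sections \ref{sec2} and \ref{sec3}, $x$-derivatives are taken at fixed $\eta$.

\begin{lemma}\label{equiv}
Smooth attached solutions of \eqref{Pr} correspond one to one to smooth solutions $(w,P(x))$, with $w>0$ on $\RR\times[0,1]$, of
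\begin{equation}\label{W}
h\,(RU^2w_x+P')=\cD w,\qquad \int_0^1h\,d\eta=s(x),\qquad h=(2w)^{-1/2}.
\end{equation}
The Poiseuille flows correspond to the constants $w_\pm=1/(2s_\pm^2)$.
\end{lemma}

\begin{proof}
We have $u=U/h$ and $v=uY_x$. The convective term in \eqref{Pr} is the derivative of $u^2/2=U^2w$ at fixed $\eta$. Moreover $u_y=Uw_\eta+2U'w$, so that $u_{yy}=h^{-1}\cD w$. This gives \eqref{W}. Conversely, given $w$, put $Y=s_0+\int_0^\eta h$ and $\psi(x,Y(x,\eta))=\Psi(\eta)$.
\end{proof}

\subsection{A regularized problem}
Equation \eqref{W} degenerates at $\eta=0,1$. For $0\le\mu\le1$ we consider \eqref{defs}--\eqref{W} with
\begin{equation}\label{reg}
U=\mu+6\eta(1-\eta),\qquad\text{and}\qquad w_\eta=0\ \text{ at }\eta=0,1\ \text{ if }\mu>0 .
\end{equation}
For a solution of this problem, define
\[
y=\int_0^\eta h,\quad \psi=\int_0^\eta U,\quad u=\frac Uh,\quad z=\frac{u^2}2=U^2w,\quad g=u_{yy},\quad \phi=\frac{h_x}h .
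\]
Thus $y\in[0,s]$ is now measured from the lower wall, and $\psi\in[0,m]$ with $m=1+\mu$. We have $d\psi=u\,dy$, $z_\psi=u_y$ and $z_x=-u^2\phi$. Problem \eqref{W} gives
\begin{equation}\label{basic}
g=uz_{\psi\psi}=h^{-1}\cD w=Rz_x+P'=P'-Ru^2\phi,\qquad \int_0^s\phi\,dy=s'.
\end{equation}

\begin{lemma}\label{identities}
Let $w$ be a smooth solution and put $E(x)=\int_0^su^2\phi^2dy$. Then
\begin{equation}\label{energy}
\frac R2E'+\int_0^s\Big(u\phi_y^2-\tfrac12(g+3P')\phi^2\Big)dy-\big[u_y\phi^2\big]_{y=0}^{y=s}=P''s',
\end{equation}
and the boundary term on the left, with its sign, is nonnegative. If $\mu>0$, then also
\begin{gather}
Rg_x=ug_{\psi\psi}+\frac{g-P'}{u^2}\,g,\label{geq}\\
\partial_ng=-12\mu^{-2}(g-P'),\qquad |u_y|=6\mu^{-2}u^2\qquad\text{at }\psi=0,m,\label{gbc}\\
P'\int_0^s\frac{dy}{u^2}=Rs'+\int_0^s\frac g{u^2}\,dy,\label{mean}
\end{gather}
where $\partial_n$ is the outward derivative in $\psi$.
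\end{lemma}

\begin{proof}
Differentiating $g=uz_{\psi\psi}$ gives $g_x=-\phi g+u(z_x)_{\psi\psi}$. Together with \eqref{basic}, this yields \eqref{geq}, and also
\[
P''-R(u^2\phi)_x=-\phi g-(2u_y\phi+u\phi_y)_y .
\]
Multiply the last equation by $\phi\,dy=\phi\,d\psi/u$ and integrate. Since $u\phi_y=0$ at both ends,
\[
-\int(2u_y\phi+u\phi_y)_y\,\phi\,dy=\int(u\phi_y^2-g\phi^2)\,dy-[u_y\phi^2].
\]
Furthermore $(u^2\phi)_x\phi/u=\frac12(u\phi^2)_x+\frac32u_x\phi^2$ and $Ru_x\,d\psi=(g-P')\,dy$. This proves \eqref{energy}. At the ends $u_y=2U'w$, which is positive at $y=0$ and negative at $y=s$, and which equals $U'u^2/\mu^2$ if $\mu>0$. The first part of \eqref{gbc} is the condition $\phi_\eta=0$, written for $R\phi=(P'-g)/u^2$. Finally, \eqref{mean} follows from \eqref{basic}.
\end{proof}

\subsection{Some inequalities}
If $u\ge0$ is concave on $[0,s]$ and $\int u\,dy=m\in[1,2]$, then $m/s\le\max u\le2m/s$, and
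\begin{equation}\label{poinc}
c\min(y,s-y)\le u\le C,\qquad \int_0^s(f-\bar f)^2dy\le C\int_0^suf_y^2\,dy .
\end{equation}
Here $\bar f$ is the mean of $f$, and the last inequality is the spectral gap of the Legendre operator.

For functions of $\eta\in(0,1)$, let $|f|_0$ and $|f|_{-1}$ be the norms in $L^2$ and $H^{-1}$, and put $|f|_*^2=|f|_0^2+|U^{1/2}f_\eta|_0^2$. Clearly $|\cD f|_{-1}\le C|f|_*$. If $a$ is Lipschitz and $Uf_\eta=0$ at $\eta=0,1$, then integration by parts gives
\begin{equation}\label{coerc}
-\int_0^1af\,\cD f=\int_0^1\big(aUf_\eta^2+a_\eta Uff_\eta+(a_\eta U'+12a)f^2\big)+6(af^2)(0)+6(af^2)(1).
\end{equation}

\begin{lemma}\label{interp}
Let $0<t\le1$ and $f\in H^1(0,1)$. Then
\begin{equation}\label{int1}
|f|_0\le t|f|_*+Ct^{-4}|U^2f|_0 .
\end{equation}
If $\mu\le ct^3$, then for every constant $\lambda\in\RR$,
\begin{equation}\label{int2}
|f|_0\le t|f|_*+Ct^{-12}|U^2f+\lambda|_{-1}.
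\end{equation}
\end{lemma}

\begin{proof}
For $r\le1/4$, Hardy's inequality gives $\int_0^rf^2\le C\int_0^{2r}\eta^2f_\eta^2+C\int_r^{2r}f^2$, and similarly near $\eta=1$. Hence $|f|_0^2\le Cr|f|_*^2+Cr^{-4}|U^2f|_0^2$, which is \eqref{int1}.

Let $F=U^2f+\lambda$ and $\mu\le r\le1$. On $(0,r)$ we have $U\le7r$, so $|\lambda|r^{1/2}\le|F|_0+49r^2|f|_0$. Therefore
\[
|U^2f|_0\le2r^{-1/2}|F|_0+49r^{3/2}|f|_0 .
\]
Insert this in \eqref{int1} with $r=ct^{8/3}$. We obtain $|f|_0\le2t|f|_*+Ct^{-16/3}|F|_0$. Now use the standard inequality $|F|_0\le r'|F_\eta|_0+C|F|_{-1}/r'$ with $r'=ct^{19/3}$, together with $|F_\eta|_0\le C|f|_*$. This gives \eqref{int2}, after replacing $t$ by $t/3$.
\end{proof}

\section{The Prandtl system in a nozzle}\label{sec3}

In this section $R$ satisfies \eqref{cond}. We write $A\lesssim B$ for $A\le C(R+R^{-1})^KB$, where $K$ depends only on the number of derivatives involved. Neither $C$ nor $K$ depends on $\mu$.

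Let $\mu>0$. We solve \eqref{W}, \eqref{reg} with $w=w_-$ for $x\le-L$. Since $h_x=-h^3w_x$, the constraint $\int h=s$ is equivalent to
\[
P'\int_0^1h^3U^{-2}d\eta=Rs'+\int_0^1h^2U^{-2}\cD w\,d\eta .
\]
After one integration by parts, this expresses $P'$ as a smooth function of $x$ and of the positive function $w(x,\cdot)\in C^1[0,1]$. So the problem is a quasilinear uniformly parabolic Neumann problem with a nonlocal term of lower order. The contraction principle and the Schauder estimates \cite{LSU} give a unique maximal solution on an interval $(-\infty,X_*)$. It is smooth, also across $x=-L$, because it is stationary before that point. It can be continued as long as $w$, $1/w$ and $w_{\eta\eta}$ stay bounded.

\begin{lemma}\label{signs}
If $\mu$ is small enough, depending on $R$ and the nozzle, then $g<0$ and $P'<0$ for all $x<X_*$.
\end{lemma}

\begin{proof}
For $x\le-L$ we have $g=P'=-12s_-^{-3}$. Suppose that $x_0<X_*$ is the first point at which one of the two strict inequalities fails. Then $u(x_0,\cdot)$ is concave. Let $M$ be its maximum and $b$ the larger of its two boundary values, and put $J=\int|g|\,dy$. Concavity and \eqref{gbc} give
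\[
M\le b+\frac{Js}4,\qquad sM\le2m,\qquad J\ge6\mu^{-2}b^2 .
\]
Fix $\delta\in(0,1)$. If $b\ge\delta M$, then $J/M^2\ge6\delta^2\mu^{-2}$. If $b<\delta M$, then $J/M^2\ge4(1-\delta)/(sM)\ge2(1-\delta)/m$. By \eqref{cond}, we may choose $\delta$ and then $\mu$ so small that in both cases
\[
\int\frac{|g|}{u^2}\,dy\ge\frac J{M^2}>Rs'(x_0).
\]
Then \eqref{mean} shows that $P'(x_0)<0$.

Hence $g(x_0,\cdot)$ vanishes somewhere. An interior zero is excluded by the strong maximum principle for \eqref{geq}. At a boundary zero we would have $\partial_ng\ge0$, whereas \eqref{gbc} gives $\partial_ng=12\mu^{-2}P'<0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{first}
For such $\mu$ the solution is global, and
\begin{equation}\label{pointwise}
w\ge c,\qquad w+|w_\eta|+|g|+|P'|+U^2|w_x|\lesssim1,
\end{equation}
\begin{equation}\label{level1}
\sup_x|Uw_x|_0^2+\int_\RR|w_x|_*^2\,dx\lesssim1,\qquad \int_X^\infty|w_x|_0^2\,dx\lesssim e^{-c(X-L)/R}\quad(X\ge L).
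\end{equation}
\end{proposition}

\begin{proof}
We first argue on $(-\infty,X_*)$. By Lemma \ref{signs}, the inequalities \eqref{poinc} apply.

{\it Step 1. The pressure gradient.} Multiply $P'=g+Ru^2\phi$ by $\chi=y^2(s-y)^2$ and integrate. Since $\int\chi g=\int\chi_{yy}u$ is bounded, we get
\begin{equation}\label{P1}
|P'|\le C(1+RE^{1/2}).
\end{equation}
Let $D=\int(u\phi_y^2+\phi^2)\,dy$. Then $E\le CD$, and $D\le C\int u\phi_y^2+C(s')^2$ by \eqref{poinc} and \eqref{basic}. So \eqref{energy} and Lemma \ref{signs} give
\begin{equation}\label{E1}
\Big(\frac R2E-P's'\Big)'+cD\le C(s')^2-P's''.
\end{equation}
By \eqref{P1},
\[
|P's''|\le\frac c2D+C(1+R^2)\mathbf 1_{[-L,L]},\qquad |P's'|\le\frac R4E+C(1+R).
\]
Integration yields $R\sup E+\int D\,dx\le C(1+R^2)$. Hence $|P'|\lesssim1$. For $x\ge L$, \eqref{E1} reads $\frac R2E'+cD\le0$, so that $\int_X^\infty D\,dx\lesssim e^{-c(X-L)/R}$.

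{\it Step 2. The bound on $g$.} Let $B>\sup|P'|$, and suppose that $g$ reaches the value $-B$ for a first time. At that point $g-P'<0$. If the point is interior, then $g_x\le0$, while the right side of \eqref{geq} is positive. If it lies on the boundary, then $\partial_ng\le0$, which contradicts \eqref{gbc}. Thus $|g|\le\sup|P'|\lesssim1$. Since $RU^2w_x=g-P'$, also $U^2|w_x|\lesssim1$.

{\it Step 3. The bounds on $w$.} At a maximum of $w(x,\cdot)$ we have $hg=\cD w\le-24w$, that is, $|g|\ge12h^{-3}$. So $w\lesssim1$.

Next, $z$ is concave in $\psi$ and $\max z\ge c$. At $\psi=0$ we have $z=\mu^2w$ and $z_\psi=12w$. Hence $\max z\le(\mu^2+12m)\,w(x,0)$, and $w(x,0)\ge c$. Likewise $w(x,1)\ge c$. By concavity,
\begin{equation}\label{zlow}
z\ge c\big(\mu^2+\min(\psi,m-\psi)\big)\ge cU^2,
\end{equation}
and so $w\ge c$. Finally, \eqref{defs} and \eqref{reg} give
\begin{equation}\label{rep}
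U^3w_\eta=\int_0^\eta U^2(hg+24w)=-\int_\eta^1U^2(hg+24w),
\end{equation}
whence $|w_\eta|\lesssim1$.

For fixed $\mu$ these estimates bound $w_{\eta\eta}$, so $X_*=\infty$. Since $w_x=-\phi/h^2$, Step 1 now gives \eqref{level1}.
\end{proof}

For fixed $\mu$, the Schauder estimates bound every derivative of $w$ on $\RR\times[0,1]$. By \eqref{level1} and interpolation, every derivative of $w_x$ decays exponentially. Hence all the norms in the next proposition are finite. There we write $f_j=\partial_x^jf$ for $f=w,h,g,P$, and $\|\cdot\|$ is the norm of $L^2(\RR\times(0,1))$. We also put
\[
\cC_j:=\partial_x^j(hg)-hg_j=\sum_{i=1}^j\binom jih_i\,g_{j-i}.
\]

\begin{proposition}\label{higher}
For every $j\ge1$, if $\mu$ is small enough depending on $j$, $R$ and the nozzle, then
\begin{equation}\label{levelj}
\sup_x|Uw_j|_0^2+\int_\RR|w_j|_*^2\,dx+\sup_x|P_j|+\|\cC_j\|\lesssim1 .
\end{equation}
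\end{proposition}

\begin{proof}
The case $j=1$ follows from Proposition \ref{first}. Let $j\ge2$, assume \eqref{levelj} for all lower orders, and put
\[
S=\sup_x|Uw_j|_0,\qquad W=1+\|w_j\|.
\]

{\it Step 1. Products.} We use the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\|\partial_x^if\|_{L^{2k/i}(\RR)}\le C\|f\|_{L^\infty(\RR)}^{1-i/k}\|\partial_x^kf\|_{L^2(\RR)}^{i/k},\qquad 1\le i\le k,
\end{equation}
at fixed $\eta$. Call $a(w)w_{i_1}\cdots w_{i_l}$ a monomial of order $k=i_1+\dots+i_l$, if all $i_n\ge1$ and $a$ is a multiple of a power of $w$. By \eqref{GN} and \eqref{pointwise}, its norm is $\lesssim\|w_k\|$. In particular $\|h_k\|\lesssim1$ for $1\le k<j$, and $\|h_j\|\lesssim W$.

A monomial of order $j+1$ with $l\ge2$ is a product of two monomials, of orders at most $j$ and at most $j-1$. Its $L^1$ norm is therefore $\lesssim W$. It follows that for any power $a$ of $w$,
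\begin{equation}\label{rem}
\partial_x^ja(w)=a'(w)w_j+r,\qquad \sup_x\int_0^1|r|\,d\eta\le\|r_x\|_{L^1(\RR\times(0,1))}\lesssim W.
\end{equation}

{\it Step 2. The pressure and the commutator.} Multiply \eqref{W} by $U^2$ and integrate. Since $hw_x=(1/h)_x$, we find
\begin{equation}\label{Pformula}
P'\int_0^1U^2h\,d\eta=-24\int_0^1U^2w\,d\eta-R\frac d{dx}\int_0^1\frac{U^4}h\,d\eta .
\end{equation}
By \eqref{rem}, the $j$-th derivatives of these three integrals are $\lesssim S+W$. By the same argument and the induction hypothesis, their lower derivatives are $\lesssim1$. Hence
\begin{equation}\label{Pj}
\sup|P_j|\lesssim S+W.
\end{equation}

In $\cC_j$, the term $h_jg$ has norm $\lesssim W$. For $1\le i<j$ we have $g_{j-i}=RU^2w_{j+1-i}+P_{j+1-i}$. Applying \eqref{GN} to $h_1$ and $w_1$, we get for each $\eta$
\[
\|h_iw_{j+1-i}\|_{L^2_x}\le C\big(\|h_1\|_{L^\infty_x}\|w_j\|_{L^2_x}+\|w_1\|_{L^\infty_x}\|h_j\|_{L^2_x}\big).
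\]
Since $U^2(|h_1|+|w_1|)\lesssim1$, this gives $\|U^2h_iw_{j+1-i}\|\lesssim W$. Also $\|h_iP_{j+1-i}\|\lesssim S+W$ by \eqref{Pj}. Therefore
\begin{equation}\label{Cj}
\|\cC_j\|\lesssim S+W.
\end{equation}

{\it Step 3. The energy estimate.} Multiply
\[
h\,(RU^2w_{j+1}+P_{j+1})+\cC_j=\cD w_j
\]
by $h^2w_j$, and integrate over $(-\infty,X)\times(0,1)$. The first term gives $\frac R2\int U^2h^3w_j^2\,d\eta$ at $x=X$, with an error $\lesssim W^2$ because $U^2|h_1|\lesssim1$. For the viscous term we use \eqref{coerc} with $a=h^2$. It controls $\frac12\iint h^2U(\partial_\eta w_j)^2$, again with an error $\lesssim W^2$.

The pressure term is $\int_{-\infty}^XP_{j+1}\kappa\,dx$, where $\kappa=\int_0^1h^3w_j\,d\eta$. By \eqref{rem} with $a(w)=h$, and the constraint $\int h=s$, we have $\kappa=-s^{(j)}+\int_0^1r\,d\eta$. So $\|\kappa'\|_{L^1(\RR)}\lesssim W$. After an integration by parts, the pressure term is at most $2\sup|P_j|\,\|\kappa'\|_{L^1}\lesssim(S+W)W$. The commutator term has the same bound, by \eqref{Cj}. Taking the supremum over $X$ and absorbing $S$, we obtain
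\begin{equation}\label{SW}
S^2+\int_\RR|w_j|_*^2\,dx\lesssim W^2 .
\end{equation}

{\it Step 4. Closing the estimate.} The equation of order $j-1$ reads
\[
RU^2w_j+P_j=h^{-1}(\cD w_{j-1}-\cC_{j-1}).
\]
Multiplication by $h^{-1}$ has norm $\lesssim1$ on $H^{-1}(0,1)$, by \eqref{pointwise}. So the induction hypothesis gives $\int|U^2w_j+P_j/R|_{-1}^2\,dx\lesssim1$. Apply \eqref{int2} for each $x$, with $\lambda=P_j/R$. For $\mu\le ct^3$ we get
\[
W^2\lesssim t^2\int_\RR|w_j|_*^2\,dx+t^{-24}.
\]
Choose $t=c(R+R^{-1})^{-K}$ so small that, by \eqref{SW}, the first term on the right is absorbed. Then $W\lesssim1$, and \eqref{Pj}--\eqref{SW} give \eqref{levelj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
{\it Step 1. Existence.} By \eqref{Pformula} and Proposition \ref{higher}, we also have $\|P_{j+1}\|_{L^2(\RR)}\lesssim1$ for $j\ge1$. Hence $\|\partial_x^j(hg)\|\lesssim1$ for $j\ge1$.

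Let $\mu\to0$. By \eqref{pointwise} and \eqref{level1}, along a sequence $w$ converges locally uniformly, while $w_\eta$, $g$ and the $x$-derivatives converge weakly. The limit solves \eqref{W} with $\mu=0$. It satisfies $g\le0$, $P'\le0$, the formula \eqref{rep}, and all the bounds above.

{\it Step 2. Regularity.} On $(0,\frac12)$ we can write
\[
U^{-3}\int_0^\eta U^2f=\int_0^1a(t,\eta)\,t^2f(t\eta)\,dt
\]
with $a$ smooth. This operator is therefore bounded on $H^k(0,\frac12)$ for every $k\ge0$, and the same holds near $\eta=1$. By \eqref{rep},
\[
\|w_j\|_{H^{k+1}(0,1)}\le C\big(\|w_j\|_{H^k(0,1)}+\|\partial_x^j(hg)\|_{H^k(0,1)}\big),\qquad j,k\ge0 .
\]
The case $k=0$ bounds $w_j$ in $L^2_xH^1_\eta$ for all $j\ge1$, and \eqref{pointwise} bounds $w$ in $L^\infty_xH^1_\eta$. For $k\ge1$ the space $H^k(0,1)$ is an algebra, and $g=RU^2w_1+P'$. Induction on $k$ thus bounds $w$ in $L^\infty_xH^k_\eta$, and $w_j$ in $L^2_xH^k_\eta\cap L^\infty_xH^k_\eta$ for all $j\ge1$. Consequently
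\[
\|w\|_{C^k}+\|w_x\|_{H^k(\RR\times(0,1))}\lesssim1\qquad\text{for every }k.
\]
Lemma \ref{equiv} now gives a smooth attached solution satisfying (a). Since $Y=s_0+\int_0^\eta h$ and $1\lesssim h\le C$, it satisfies (c).

By \eqref{level1} and interpolation, all derivatives of $w_x$ decay exponentially as $x\to+\infty$. So $w$ converges exponentially, with all derivatives, to a profile for which $u_{yy}$ is constant. This profile is $u_+$, which proves (b).

{\it Step 3. Uniqueness.} Let $(\tilde w,\tilde P)$ be another solution in the stated class. For $x$ sufficiently negative it satisfies $\tilde g<0$. It also satisfies $\tilde P'<0$ there, since $\tilde P'=\tilde g$ on the walls. Then \eqref{energy} and \eqref{poinc} give $R\tilde E'\le-c\tilde E$. As $\tilde E$ is bounded near $-\infty$, it vanishes there, and so $\tilde w=w_-$ for $x$ sufficiently negative.

The difference $f=\tilde w-w$ satisfies
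\[
\tilde h\,(RU^2f_x+\tilde P'-P')+(\tilde h-h)g=\cD f .
\]
Multiply by $(h-\tilde h)/\tilde h$, which equals $af$ with $a$ smooth and positive. The pressure term drops out because $\int(h-\tilde h)\,d\eta=0$. By \eqref{coerc} and \eqref{int1}, on each bounded interval
\[
\frac d{dx}\int_0^1U^2\tilde h\,af^2\,d\eta\le C'\int_0^1U^2\tilde h\,af^2\,d\eta ,
\]
with $C'$ depending on the two solutions. Hence $f=0$, and then $\tilde P'=P'$.
\end{proof}

\section{Navier--Stokes flows in a long nozzle}\label{sec4}

We return to Eulerian variables. A function of $(x,y)\in\Omega$ is regarded as a function on $\Omega_\eps$ through $(x,y)=(\eps x_1,x_2)$. The symbols $\nabla$ and $\Delta$, and the subscripts $1,2$ on scalar functions, refer to derivatives in $(x_1,x_2)$. Norms are taken on $\Omega_\eps$ unless indicated otherwise. Put $\{f,g\}=f_2g_1-f_1g_2$. Since $\Omega_\eps$ is simply connected, $\bV=\Phi(\psi_2,-\psi_1)$ solves the Navier--Stokes equations if and only if
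\begin{equation}\label{NSpsi}
\Delta^2\psi=\Phi\{\psi,\Delta\psi\}.
\end{equation}

Let $R=\eps\Phi$ and $N\ge2+R$. For a function $\psi^a$ on $\overline\Omega$, put
\[
u=\psi^a_y,\qquad v=-\psi^a_x,\qquad \Pi=u_{yy}-R(uu_x+vu_y).
\]
We call $\psi^a$ an \emph{approximate solution of size $N$} if the following hold.
\begin{enumerate}
\item[(H1)] $\psi^a$ is smooth, with bounded derivatives of every order. It equals $0$ on the lower wall and $1$ on the upper wall, $u=v=0$ on both walls, and $\|\psi^a\|_{C^4(\overline\Omega)}+\|\psi^a_x\|_{H^3(\Omega)}\le N$.
\item[(H2)] $u_{yy}\le0$ and $\Pi\le0$.
\item[(H3)] $\|\Pi_y\|_{L^\infty(\Omega)}+\|\Pi_y\|_{L^2(\Omega)}\le\eps^2$.
\end{enumerate}

In this section $A\lesssim B$ means $A\le CN^KB$ with an absolute constant $K$. We assume that $N\le\eps^{-\delta}$, where the absolute constant $\delta>0$ and then $\eps$ are so small that each of the finitely many factors $CN^K$ below is at most $\eps^{-1/40}$.

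By \eqref{poinc}, $u\ge cd$, where $d$ is the vertical distance to the nearer wall. Since $u$ and $v$ both vanish on the walls, $v/u$ has norm $\lesssim1$ in $C^1(\overline\Omega)$. Let $\omega=\Delta\psi^a$ and
\[
F=\Delta^2\psi^a-\Phi\{\psi^a,\omega\},\qquad \cL\varphi=\Delta^2\varphi-\Phi\big(\{\psi^a,\Delta\varphi\}+\{\varphi,\omega\}\big).
\]
Then $\psi=\psi^a+\varphi$ solves \eqref{NSpsi} if and only if
\begin{equation}\label{pert}
\cL\varphi=-F+\Phi\{\varphi,\Delta\varphi\}.
\end{equation}
The function $F$ equals $\Pi_y$ plus terms which carry a factor $\eps^2$ and at least one $x$-derivative of $\psi^a$. Since $dx_1=dx/\eps$, it follows that
\begin{equation}\label{res}
\|F\|_{L^2}\lesssim\eps^{3/2}.
\end{equation}

Let $Z=H^4\cap H^2_0$. For $\varphi\in Z$, Hardy's inequality shows that $\zeta=\varphi/u$ belongs to $H^3\cap H^1_0$. Define
\[
[\zeta]^2=\int_{\Omega_\eps}\big(u|\nabla^2\zeta|^2+|\nabla\zeta|^2\big).
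\]
By Poincar\'e's inequality, $\|\zeta\|_{H^1}+\|\varphi\|_{H^2}\lesssim[\zeta]$.

\begin{lemma}\label{coercive}
For every $\varphi\in Z$ we have $[\zeta]^2\lesssim\int\zeta\,\cL\varphi$.
\end{lemma}

\begin{proof}
{\it Step 1. The viscous term.} Let $n$ be the outward normal. Since $\zeta=0$ on the boundary,
\[
\int\zeta\Delta^2\varphi=\int\varphi_{ij}\zeta_{ij}-\int_{\partial\Omega_\eps}\varphi_{ij}\zeta_in_j .
\]
Here $\varphi_{ij}=u\zeta_{ij}+u_i\zeta_j+u_j\zeta_i+u_{ij}\zeta$. So the boundary integrand is $2\,\partial_nu\,(\partial_n\zeta)^2$, and
\[
\varphi_{ij}\zeta_{ij}=u|\nabla^2\zeta|^2+\nabla u\cdot\nabla|\nabla\zeta|^2+u_{ij}\zeta\zeta_{ij}.
\]
Integrating the last two terms by parts gives
\begin{equation}\label{visc}
\begin{split}
\int\zeta\Delta^2\varphi={}&\int\big(u|\nabla^2\zeta|^2-\Delta u\,|\nabla\zeta|^2-u_{ij}\zeta_i\zeta_j-\zeta\,\nabla\Delta u\cdot\nabla\zeta\big)\\
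&-\int_{\partial\Omega_\eps}\partial_nu\,(\partial_n\zeta)^2 .
\end{split}
\end{equation}
The last term, with its sign, is nonnegative.

{\it Step 2. The inertial term.} Put $\vartheta=\eps v/u$ and $T=\partial_1+\vartheta\partial_2$. Then $\{\psi^a,f\}=uTf$ and $u\vartheta_2=-Tu$. Let $J=\{\psi^a,\omega\}$. We have
\[
\Delta\varphi=\zeta\omega_2+u^{-1}\operatorname{div}(u^2\nabla\zeta),\qquad \omega_2\{\psi^a,\zeta\}+u\{\zeta,\omega\}=\zeta_2J .
\]
Therefore
\[
\{\psi^a,\Delta\varphi\}+\{\varphi,\omega\}=\partial_2(\zeta J)+uT\big(u^{-1}\operatorname{div}(u^2\nabla\zeta)\big).
\]
The operator $uT$ is skew-symmetric, and $\nabla T\zeta=T\nabla\zeta+\zeta_2\nabla\vartheta$. Hence
\begin{equation}\label{inert}
\begin{split}
-\int\zeta\big(\{\psi^a,\Delta\varphi\}+\{\varphi,\omega\}\big)&=\int\big(J\zeta\zeta_2-u^2\nabla\zeta\cdot\nabla T\zeta\big)\\
&=\int\Big(J\zeta\zeta_2+\tfrac12uTu\,(\zeta_1^2+3\zeta_2^2)-u^2\vartheta_1\zeta_1\zeta_2\Big).
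\end{split}
\end{equation}

{\it Step 3. The sum.} Add $\Phi$ times \eqref{inert} to \eqref{visc}. We have $\Phi\,uTu=u_{22}-\Pi$. By (H1) and (H3),
\[
|\Phi J-\partial_2\Delta u|+|\Phi\vartheta_1|+|u_{11}|+|u_{12}|+|\partial_1\Delta u|\lesssim\eps .
\]
It follows that
\[
\int\zeta\,\cL\varphi\ge\int\Big(u|\nabla^2\zeta|^2-\tfrac12(u_{22}+\Pi)\zeta_1^2-\tfrac12(u_{22}+3\Pi)\zeta_2^2\Big)-CN^K\eps\|\zeta\|_{H^1}^2 .
\]
By (H2), the integral on the right is at least $\int(u|\nabla^2\zeta|^2+\frac12|u_{22}||\nabla\zeta|^2)$.

On each cross section, $|u_{22}|\le N$ and $\int|u_{22}|\,dx_2\ge4s^{-2}$. So the mean $\bar f$ of a function $f$ over the section satisfies
\[
4s^{-2}\bar f^2\le2\int|u_{22}|f^2dx_2+2N\int(f-\bar f)^2dx_2 .
\]
Together with \eqref{poinc}, this gives $\int f^2dx_2\lesssim\int(uf_2^2+|u_{22}|f^2)\,dx_2$. Take $f=\zeta_1$ and $f=\zeta_2$, and absorb the error term. The lemma follows.
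\end{proof}

The domains $\Omega_\eps$, $\eps\le1$, have uniformly bounded width and uniformly smooth boundaries. So the elliptic estimates
\begin{equation}\label{ell}
\|\varphi\|_{H^{k+4}}\le C\|\Delta^2\varphi\|_{H^k},\qquad \varphi\in H^2_0,\quad k=-1,0,
\end{equation}
hold uniformly in $\eps$.

\begin{lemma}\label{inverse}
The operator $\cL:Z\to L^2$ is an isomorphism. For $f\in L^2$ and $\varphi',\varphi''\in Z$,
\begin{equation}\label{bilin}
\|\cL^{-1}f\|_{H^2}\lesssim\|f\|_{L^2},\qquad \|\cL^{-1}\{\varphi',\Delta\varphi''\}\|_{H^2}\lesssim\|\varphi'\|_{H^2}\|\varphi''\|_{H^2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\int\zeta\varphi=\int u\zeta^2\ge0$, Lemma \ref{coercive} gives $\|\varphi\|_{H^2}\lesssim\|(\cL+\lambda)\varphi\|_{L^2}$ for every $\lambda\ge0$. By \eqref{ell} and interpolation, the $H^4$ norm obeys the same bound, with a constant which depends on $\eps$ and is locally uniform in $\lambda$. For large $\lambda$, the operator $\cL+\lambda$ is onto by the Lax--Milgram lemma and \eqref{ell}. The method of continuity shows that $\cL$ is onto, and the first estimate follows.

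For the second, let $\cL\varphi=\{\varphi',\Delta\varphi''\}$. By Lemma \ref{coercive},
\[
[\zeta]^2\lesssim\Big|\int\Delta\varphi''\,\{\varphi',\zeta\}\Big| .
\]
As $\nabla\varphi'$ vanishes on the walls and $d\le Cu$, we have
\[
|\nabla\varphi'|\le Cu^{1/2}\|\nabla^2\varphi'(x_1,\cdot)\|_{L^2(dx_2)}.
\]
Moreover, since $u=0$ on the walls,
\[
\sup_{x_1}\int u|\nabla\zeta|^2dx_2\le\int_{\Omega_\eps}\big|\partial_1(u|\nabla\zeta|^2)\big|\lesssim[\zeta]^2 .
\]
The Cauchy--Schwarz inequality, first in $x_2$ and then in $x_1$, gives $[\zeta]\lesssim\|\varphi'\|_{H^2}\|\varphi''\|_{H^2}$.
\end{proof}

\begin{proposition}\label{exact}
Equation \eqref{pert} has exactly one solution $\varphi\in H^2_0$ with $\Phi\|\varphi\|_{H^2}\le\eps^{1/20}$. It is smooth, belongs to $Z$, and satisfies
\[
\|\varphi\|_{H^2}\lesssim\eps^{3/2},\qquad \|\varphi\|_{C^2}\lesssim\eps^{1/4}.
\]
\end{proposition}

\begin{proof}
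By density, the bilinear map in \eqref{bilin} extends to a bounded map $\mathcal B:H^2_0\times H^2_0\to H^2_0$. By \eqref{res} and \eqref{bilin}, the map $\varphi\mapsto-\cL^{-1}F+\Phi\mathcal B(\varphi,\varphi)$ is a contraction of the ball $\Phi\|\varphi\|_{H^2}\le\eps^{1/20}$ into itself. Its fixed point solves \eqref{pert} in the sense of distributions and satisfies $\|\varphi\|_{H^2}\lesssim\eps^{3/2}$.

Every solution of \eqref{pert} in $H^2_0$ is smooth and belongs to $Z$. Indeed, $\{\varphi,\Delta\varphi\}$ is the divergence of a field which is bounded in $L^{3/2}$ on the pieces of $\Omega_\eps$ of unit length. Local elliptic estimates then show that $\nabla\varphi$ is bounded, after which \eqref{ell} applies twice. So every such solution is a fixed point of the map above, and uniqueness in the ball follows.

Writing the brackets as divergences, we get from \eqref{ell}
\begin{align*}
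\|\varphi\|_{H^3}&\le C\|F\|_{L^2}+C\Phi\,(N+\|\varphi\|_{H^3})\|\varphi\|_{H^2},\\
\|\varphi\|_{H^4}&\le C\|F\|_{L^2}+C\Phi\,(N+\|\varphi\|_{H^3})\|\varphi\|_{H^3}.
\end{align*}
Since $\Phi\le N/\eps$ and $\Phi\|\varphi\|_{H^2}$ is small, these give $\|\varphi\|_{H^3}\lesssim\eps^{1/2}$ and $\|\varphi\|_{H^4}\lesssim\eps^{-1/2}$. Finally, $\|\varphi\|_{C^2}\le C\|\varphi\|_{H^3}^{3/4}\|\varphi\|_{H^4}^{1/4}\lesssim\eps^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose first that $\eps^\sigma\le R\le\eps^{-\sigma}$. Let $\psi^a$ be the stream function of Theorem \ref{thmA}. Then $\Pi=P'(x)$, so (H2) and (H3) hold. By part (c) of that theorem, (H1) holds with $N=C\eps^{-K\sigma}$ for an absolute constant $K$. Fix $\sigma=\delta/(2K)$. Then $N\le\eps^{-\delta}$ for small $\eps$.

Suppose next that $R<\eps^\sigma$. Here we use the lubrication expansion. Let $\psi^{(0)}=\Psi((y-s_0)/s)$, and for $k\ge1$ define $\psi^{(k)}$ by
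\[
\psi^{(k)}_{yyyy}=\sum_{i+j=k-1}\big(\psi^{(i)}_y\psi^{(j)}_{xyy}-\psi^{(i)}_x\psi^{(j)}_{yyy}\big),\qquad \psi^{(k)}=\psi^{(k)}_y=0\ \text{ on }\partial\Omega .
\]
These functions are smooth and vanish for $|x|\ge L$. Put $\psi^a=\sum_{k=0}^nR^k\psi^{(k)}$, where $(n+1)\sigma\ge3$. Then $\Pi_y=O(\eps^3)$ is supported in $|x|\le L$. Both $u_{yy}$ and $\Pi$ equal $-12s^{-3}+O(R)$. So for small $\eps$, (H1)--(H3) hold with $N$ independent of $\eps$.

In both cases Proposition \ref{exact} yields a smooth solution $\psi=\psi^a+\varphi$ of \eqref{NSpsi}. The velocity $\bV=\Phi(\psi_2,-\psi_1)$ vanishes on the walls. The approximate velocity tends exponentially to the Poiseuille flows, and $\varphi\in H^4$. Hence the far field condition in \eqref{NS} holds, and the convergence is uniform. Moreover,
\[
V_1/\Phi=u+\varphi_2\ge\big(c-\|\varphi\|_{C^2}\big)\,d>0\qquad\text{in }\Omega_\eps .
\]
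The estimates \eqref{close} follow from Proposition \ref{exact}. Any solution of \eqref{NS} with $\|\bV-\bV^a\|_{H^1}\le\eps^{1/10}$ has a stream function $\psi^a+\varphi$ with $\varphi\in H^2_0$ and $\Phi\|\varphi\|_{H^2}\le C\eps^{1/10}$. So uniqueness follows from the same proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By \eqref{close}, it suffices to treat the Prandtl solutions. We use the variables $(x,\psi)$ of Section \ref{sec2} with $\mu=0$, and normalize $P(-L)=0$, so that $P\le0$ for $x\ge-L$. For $x\le-L$ there is nothing to prove.

The function $z$ is concave in $\psi$ and vanishes at $\psi=0,1$. By \eqref{poinc} and \eqref{zlow}, $c\min(\psi,1-\psi)\le z\le C$, uniformly in $R$. Hence
\[
\int_0^1\psi(1-\psi)|z_{\psi\psi}|\,d\psi=2\int_0^1z\,d\psi\le C.
\]
Since $(z+P/R)_x=uz_{\psi\psi}/R$, we get
\[
\int_0^1\psi(1-\psi)\,\big|z(x,\psi)+P(x)/R-z_-(\psi)\big|\,d\psi\le\frac{C(x+L)}R,\qquad x\ge-L .
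\]
Let $R_n\to\infty$ and $x_n\to x$ with $x_n\ge-L$, and denote the corresponding solutions by $z_n,P_n$. The last inequality shows that $P_n(x_n)/R_n$ is bounded, so a subsequence tends to some $\bar p\le0$. The concave functions $z_n(x_n,\cdot)$ then converge to $z_--\bar p$, locally uniformly in $(0,1)$.

By dominated convergence, $\int_0^\psi(2z_n(x_n,t))^{-1/2}dt$ converges uniformly in $\psi\in[0,1]$ to $\int_0^\psi(2z_-(t)-2\bar p)^{-1/2}dt$. At $\psi=1$ the first integral equals $s(x_n)$. Therefore $\bar p=p^E(x)$, and the streamlines converge to those defined by \eqref{Euler}. Since $u=\sqrt{2z}$, this proves that $u\to\psi^E_y$ locally uniformly in $\Omega$.
\end{proof}

\end{document}
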